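\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Fixo}{\operatorname{Fix}^{\circ}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\tg}{\tilde{g}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

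\title{Characters of the Group of Hamiltonian Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the characters (normalized positive definite class functions) of
the group of Hamiltonian diffeomorphisms of a closed connected symplectic
manifold. We show that they are given by integrals over fixed points. The
integrand depends only on the symplectic action and on the framed loops
traced by the fixed points. This classifies all characters that satisfy a
natural continuity condition. Without any continuity assumption, it
determines every character on every diffeomorphism whose fixed set has
boundary of measure zero.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Characters and fixed points}

A {\it character} of a group $G$ is a positive definite function $\chi$ on
$G$ which is constant on conjugacy classes and satisfies $\chi(1)=1$.
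Equivalently $\chi=\tau\circ\pi$, where $\pi$ is a unitary representation
generating a von Neumann algebra with a faithful normal tracial state
$\tau$. The characters form a compact convex set. Its extreme points, the
{\it extremal} characters, are those for which the algebra is a factor
\cite{Th1}. Every group has the trivial character $1$ and the regular
character $\delta_1$, the indicator function of the identity.

The problem of finding all characters of a large group goes back to
Thoma's solution for the infinite symmetric group \cite{Th2}. For some
groups there is essentially nothing beyond the obvious characters
\cite{Be}, \cite{PT}, \cite{DM2}. On the other hand, an action preserving
a probability measure $\mu$ gives the character $\mu(\Fix g)$, and Vershik
\cite{V} has raised the question of how far characters are accounted for
by fixed points in this way. The results closest to ours are those of
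Dudko \cite{D} and of Dudko and Medynets \cite{DM1}. They treat the full
group of the ergodic hyperfinite equivalence relation (for continuous
characters) and inductive limits of symmetric groups. In those cases the
nonregular extremal characters are products of measures of fixed sets.

Here we take up the problem for
$$G=\Ham(M,\om),$$
where $(M,\om)$ is a closed connected symplectic manifold of dimension
$2n\ge2$. We know of no earlier classification for such a group. The
arguments for full groups rest on a supply of finite symmetric groups,
which $G$ lacks, and the answer is also different.

\subsection{The symplectic action}

Geometric quantization suggests what the new characters should be. The
normalized trace of a quantized symplectic map is governed, to leading
order, by its fixed points, weighted by the exponential of their action
\cite{Z}. Quantization also yields asymptotic representations of the
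universal cover of $G$ \cite{CP}. We shall not use quantization, but we
shall find that fixed point integrals of this kind are forced by
positivity alone.

We now describe the integrands. Let $F_k$ be the manifold of ordered
$k$-tuples of distinct points of $M$, each carrying a symplectic frame.
Consider pairs $(\ell,a)$, where $\ell$ is a based loop in $F_k$ and
$a\in\RR^k$. Identify $(\ell_0,a_0)$ with $(\ell_1,a_1)$ if there is a
based homotopy $u(s,t)$ from $\ell_0$ to $\ell_1$ such that
\begin{equation}\label{area}
(a_1)_i=(a_0)_i-\int\!\!\int\om(\partial_su_i,\partial_tu_i)\,ds\,dt
\qquad(i=1,\dots,k).
\end{equation}
Here $u_i$ is the track of the $i$-th point. Concatenation of loops and
addition of vectors make the equivalence classes into a group $\Ga_k$. The
constant loop gives a homomorphism from $\RR^k$ to the centre of $\Ga_k$,
with cokernel $\pi_1F_k$. Conjugacy classes in $\Ga_k$ are pairs modulo
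free homotopies satisfying (\ref{area}). They do not depend on the base
point, and the symmetric group $S_k$ acts on them.

Let $\tg$ be an element of the universal cover $\tG$ lying over $g\in G$.
Represent it by the flow $g_t$ of a Hamiltonian $H_t$ of mean zero.
Suppose that $z=(z_1,\dots,z_k)$ consists of distinct fixed points of $g$
at which $dg$ is the identity. Almost every fixed point has this property,
since the derivatives of a smooth function vanish almost everywhere on its
zero set. Choose frames at the $z_i$. Then $dg_t$ carries them around a
loop $\ell$ in $F_k$, and we put
$$\ga(\tg,z)=(\ell,a),\qquad a_i=\int_0^1H_t(g_tz_i)\,dt .$$
The conjugacy class of $\ga(\tg,z)$ is well defined (Lemma \ref{gamma}).
It records the actions of the fixed points, their Maslov indices and, on
a surface, their braiding.

For $\lambda\in\pi_1G$ the class $w_k(\lambda)=\ga(\lambda,z)$ is
independent of $z$. It combines the homomorphisms studied by Weinstein
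\cite{W} and Polterovich \cite{Pol}. Define
$$\calt_k=\{\text{$S_k$-invariant characters $\Theta$ of $\Ga_k$ with
$\Theta=1$ on $w_k(\pi_1G)$}\}.$$
For $\Theta\in\calt_k$ the number $\Theta(\ga(\tg,z))$ does not depend on
the lift $\tg$ or on the order of the points.

\subsection{Summary of results}

Let $\mu$ be the symplectic volume, scaled to have total mass one, and let
$\Fixo g$ be the interior of $\Fix g$. By {\it data} we mean numbers
$p_\infty,p_0,p_1,\dots\ge0$ with sum one, together with an element
$\Theta_k\in\calt_k$ for each finite $k$ such that $p_k>0$. For $k=0$ the
group $\Ga_0$ is trivial and any $0$-th power of a set is a single point,
of measure one.

\begin{theorem}\label{main}
\begin{enumerate}
\item For every character $\chi$ of $G$ there are unique data such that,
for all $g\in G$,
\begin{equation}\label{formula}
\chi(g)=p_\infty\delta_1(g)+\sum_kp_k\int_{(\Fixo g)^k}
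\Theta_k(\ga(\tg,z))\,d\mu^k(z)+r(g)
\end{equation}
with
$$|r(g)|\le\sum_kp_k\bigl(\mu(\Fix g)^k-\mu(\Fixo g)^k\bigr).$$
\item All data occur, and they occur with $r=0$.
\item If $\chi$ is extremal, then either $\chi=\delta_1$, or $p_k=1$ for
some finite $k$ and $\Theta_k$ is an extreme point of $\calt_k$. Every
extreme point of every $\calt_k$ arises from an extremal character.
\end{enumerate}
\end{theorem}

No continuity is assumed here. Call $g$ {\it tame} if the boundary of
$\Fix g$ has measure zero. On tame elements $r$ vanishes, so the formula is
exact. On other elements the data do not in general determine $\chi$
(Remark \ref{wild}), and we do not classify the possible remainders $r$.
This ambiguity disappears under the following condition.

Call a sequence $g_j\in G$ {\it small} if $\mu(\Fix g_j)\to1$ and the
$g_j$ are time-one maps of Hamiltonians tending to $0$ in $C^\infty$. Call
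$\chi$ {\it continuous} if $\chi(g_j)\to1$ for every small sequence. Call
$\Theta\in\calt_k$ {\it continuous} if its pullback to $\RR^k$ is
continuous.

\begin{theorem}\label{cont}
The continuous characters of $G$ are exactly the functions
\begin{equation}\label{contformula}
\chi(g)=\sum_{k<\infty}p_k\int_{(\Fix g)^k}\Theta_k(\ga(\tg,z))\,d\mu^k(z),
\end{equation}
where the data have $p_\infty=0$ and each $\Theta_k$ is continuous. The
data are unique. Such a character is extremal if and only if some $p_k=1$
and $\Theta_k$ is extreme in $\calt_k$.
\end{theorem}

When $M$ is simply connected, choose a disc $u$ bounded by the orbit of
the fixed point $x$. Let $S(x)=\int H_t(g_tx)\,dt+\int u^*\om$ be the
action. Let $m(x)\in\pi_1Sp(2n,\RR)=\ZZ$ be the class of the loop
$dg_t(x)$ in a trivialization over $u$. Changing the disc by
$A\in\pi_2M$ changes $(S,m)$ by $(\om(A),c_1(A))$.

\begin{cor}\label{explicit}
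Let $M$ be simply connected, of dimension at least four. The continuous
extremal characters of $G$ are exactly the finite products
$$\chi(g)=\prod_{i=1}^k\int_{\Fix g}e^{2\pi\sqrt{-1}\,(t_iS(x)+s_im(x))}
\,d\mu(x),\qquad t_i\in\RR,\ s_i\in\RR/\ZZ,$$
subject to two conditions:
\begin{enumerate}
\item each $t_i[\om]+s_ic_1$ takes integer values on $\pi_2M$;
\item $\sum_i(t_iS+s_im)$ is an integer on the orbits of every Hamiltonian
loop.
\end{enumerate}
The list of pairs $(t_i,s_i)$ is unique up to order.
\end{cor}

For $s_i=0$ the first condition is the prequantization condition. For
$s_i=\frac12$ it is the same condition with the half-form correction.

\medskip
\noindent{\bf Notation:}
\begin{enumerate}
\item Our sign convention is $\iota_{X_H}\om=dH$. A Hamiltonian is {\it
normalized} if it has mean zero at each time.
\item A {\it ball} is the image of an open Euclidean ball in a Darboux
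chart defined on a slightly larger ball.
\item For a finite set or tuple $z$, we write $G^z$ for the group of
elements of $G$ that equal the identity near $z$, and $\tG^z$ for its
preimage in $\tG$.
\end{enumerate}

The article has the following plan. In \S\ref{s:action} we show that $\ga$
is a complete invariant of an element of $G^z$ modulo local commutators,
and we construct the characters. In \S\ref{s:conf} we attach to an
arbitrary character a random finite subset of $M$. In \S\ref{s:formula} we
combine these to prove Theorem \ref{main}. Theorem \ref{cont} and
Corollary \ref{explicit} are proved in \S\ref{s:cont}.

We shall often use the following standard fact. If $\phi$ is positive
definite and $\phi(1)=1$, then
\begin{equation}\label{krein}
|\phi(hg)-\phi(g)|^2\le2-2\Rea\phi(h).
\end{equation}
In particular, $\phi$ descends to the quotient by any normal subgroup on
which it equals $1$.

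\section{The action of a fixed configuration}\label{s:action}

\subsection{Elementary properties}

\begin{lemma}\label{gamma}
\begin{enumerate}
\item Fix frames at $z$. Then $\ga(\tg,z)$ depends only on $\tg$, and it
is a homomorphism on the group of those $\tg$ that fix the framed
configuration. Its conjugacy class does not depend on the frames.
\item For $\tilde h\in\tG$, the classes
$\ga(\tilde h\tg\tilde h^{-1},hz)$ and $\ga(\tg,z)$ are conjugate.
\item The conjugacy class of $\ga(\tg,z)$ is locally constant as $z$ varies
among tuples in $\Fixo g$.
\end{enumerate}
\end{lemma}

\pf (1) Let $g_{s,t}$ be a homotopy of paths with fixed endpoints. Let $H$
and $K$ be the normalized Hamiltonians generating it in the $t$ and $s$
directions. The function $\partial_sH-\partial_tK+dH(X_K)$ has zero
Hamiltonian vector field and mean zero, so it vanishes. For
$u(s,t)=g_{s,t}(z_i)$ this gives
$$\partial_s\bigl(H(u)\bigr)-\partial_t\bigl(K(u)\bigr)
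=-\om(\partial_su,\partial_tu).$$
Since $K=0$ for $t=0,1$, integration gives (\ref{area}). The product
$\tg\tilde h$ is represented by $h_t$ followed by $g_th$. This proves the
homomorphism property, if the loop traversed first is written on the
right. The last assertion holds because $Sp(2n,\RR)$ is connected.

(2) The path $hg_th^{-1}$ has Hamiltonian $H_t\circ h^{-1}$, so $a$ is
unchanged. The loop is moved by the Hamiltonian isotopy $h_s$, and so it
sweeps out zero area.

(3) Let $x(s)$ be a path in $\Fixo g$ and put $u(s,t)=g_t(x(s))$. Then
$\partial_s(H_t(u))=-\om(\partial_su,\partial_tu)$, which again gives
(\ref{area}). \epf

\subsection{Local subgroups}

For a ball $B$, let $K(B)$ be the kernel of the Calabi homomorphism. It
consists of the time-one maps of Hamiltonians compactly supported in $B$
with $\int\!\!\int H_t\,d\mu\,dt=0$. For an open set $U$, let $N_U$ be the
group generated by the $K(B)$ with $\bar B\subset U$. Thus $N_B=K(B)$ and
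$gN_Ug^{-1}=N_{gU}$. We use two results of Banyaga \cite{Ba}.

\begin{enumerate}
\item[(B1)] The groups $K(B)$ and $G$ are simple and nonabelian. In
particular $N_M=G$.
\item[(B2)] Let $W$ be a connected open subset of $M$, equipped with an
open cover. Let $H_t$ be compactly supported in $W$, with
$\int\!\!\int H_t\,d\mu\,dt=0$. Then its time-one map is a product of
elements of groups $K(B)$, where each $\bar B$ lies in a member of the
cover.
\end{enumerate}
Applying (B2) with $W$ a ball, we see that $N_{\bigcup U_j}$ is generated
by the $N_{U_j}$ for any family of open sets $U_j$.

\subsection{Completeness of the invariant}

\begin{prop}\label{complete}
The homomorphism $\ga(\cdot,z):\tG^z\to\Ga_k$ is onto. If $\tg$ is in its
kernel, then $g\in N_{M\setminus z}$.
\end{prop}

\pf For $k=0$ this is (B1). For $k\ge1$ we use three constructions.

(a) {\it Lifting.} Prescribing a tangent vector to $F_k$ amounts to
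prescribing the first and second derivatives of a Hamiltonian at $k$
points. Using cutoff functions and a partition of unity on $F_k$, we may
assign to each tangent vector a normalized Hamiltonian inducing it,
smoothly and linearly on each tangent space. Hence smooth families of paths
in $F_k$ lift to smooth families of Hamiltonian isotopies, with constant
paths lifting to the identity.

(b) {\it Linearization.} Suppose that each member of a smooth compact
family $g_t$ fixes the framed configuration. In Darboux coordinates
centred at $z_i$, the maps $v\mapsto s^{-1}g_t(sv)$ form a smooth family of
symplectic embeddings of a small ball, for $0\le s\le1$. They are tangent
to the identity at $0$, and they equal the identity when $s=0$. Generate
this family in the $s$ direction by Hamiltonians vanishing at $0$, and cut
these off near $0$. We obtain $h_{s,t}\in G$ fixing the framed
configuration, with $h_{0,t}=1$ and with $h_{1,t}=g_t$ on a neighbourhood
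of $z$ independent of $t$. If $g_0,g_1\in G^z$ and the cutoff has small
enough support, then $h_{s,0}=h_{s,1}=1$.

(c) {\it Changing the action.} Choose functions $b_1,\dots,b_k$ of mean
zero with disjoint supports, such that $b_i=1$ near $z_i$. The time-one
map of $\sum a_ib_i$ lies in $G^z$, and its invariant is the constant loop
together with the vector $a$.

To prove surjectivity, lift a given loop by (a). Then make the endpoint of
the resulting path equal to the identity near $z$ by (b), and adjust the
vector $a$ by (c).

Now suppose $\ga(\tg,z)=1$. There is a contraction of the loop $\ell$
under which (\ref{area}) takes the vector $a$ to $0$. Lifting the
contraction by (a), we homotope the path $g_t$, keeping its endpoints, to
a path that fixes the framed configuration. By the computation in Lemma
\ref{gamma}(1), the new path has $a=0$. Now apply the homotopy
$h_{s,t}^{-1}g_t$ given by (b). It does not move $z$, so we still have
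$a=0$, and afterwards every $g_t$ is the identity near $z$.

The normalized Hamiltonian $H_t$ of this path is a constant $c_i(t)$ near
$z_i$, and $\int_0^1c_i\,dt=0$. Let $f_t$ be the flow of $\sum c_i(t)b_i$.
Then $f_1=1$, so the path $f_t^{-1}g_t$ ends at $g$. Its Hamiltonian is
$$\Bigl(H_t-\sum c_i(t)b_i\Bigr)\circ f_t,$$
which has mean zero and vanishes near $z$. Since $M\setminus z$ is
connected, (B2) gives $g\in N_{M\setminus z}$. \epf

Since $\pi_1G$ is central in $\tG$, it follows that each $w_k(\lambda)$ is
central in $\Ga_k$.

\subsection{Construction of characters}

\begin{prop}\label{exist}
For $\Theta\in\calt_k$, the function
$$\chi_\Theta(g)=\int_{(\Fixo g)^k}\Theta(\ga(\tg,z))\,d\mu^k(z)$$
is a character of $G$.
\end{prop}

\pf The integrand is locally constant on the tuples of distinct points,
which have full measure. For each such $z$, the function
$g\mapsto\Theta(\ga(\tg,z))$ is positive definite on the subgroup $G^z$,
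so its extension by zero is positive definite on $G$. The function
$\chi_\Theta$ is the integral of these extensions over $z$. It is a class
function by Lemma \ref{gamma}(2). \epf

\begin{lemma}\label{perturb}
Let $C\ne M$ be a closed subset of $\Fix g$. There is a smooth function
$f$ of mean zero, vanishing to infinite order on $C$, whose flow
$\phi^s_f$ has the following property. For almost every $s$, the set
$\Fix(\phi_f^sg)$ is the union of $C$ and a null set.
\end{lemma}

\pf Choose functions $f_1,f_2,\dots$ of mean zero, compactly supported in
$M\setminus C$, whose differentials have no common zero in $M\setminus C$.
Scale them so that $f=\sum t_jf_j$ converges in $C^\infty$ for all
$t_j\in[0,1]$. If the $t_j$ are independent and uniformly distributed,
then $df(x)\neq0$ with probability one for each $x\notin C$. By Fubini's
theorem we may choose $f$ with $df\ne0$ almost everywhere off $C$.

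If $df(gx)\ne0$, then $\phi_f^s(gx)=x$ for at most countably many $s$.
A second application of Fubini's theorem finishes the proof. \epf

\begin{prop}\label{unique}
The values of $p_\infty\delta_1+\sum p_k\chi_{\Theta_k}$ on tame elements
determine the data.
\end{prop}

\pf Fix a $k$-tuple $z$ and $\tg\in\tG^z$. Let $V_1,\dots,V_k$ be disjoint
round balls about the $z_i$, with closures in $\Fixo g$. Their measures
$v_1,\dots,v_k$ may be any sufficiently small positive numbers. Put
$V=\bigcup V_i$. Lemma \ref{perturb}, with $C=\bar V$, gives a tame
element $g'=\phi_f^sg\neq1$ whose fixed set is $V$ up to a null set. Since
$f$ is normalized and vanishes on $V$, we have $\ga(\tg',y)=\ga(\tg,y)$
for all tuples $y$ in $V$.

The tuples of distinct points in $V_{i_1}\times\dots\times V_{i_j}$ form a
connected set. So $\Theta_j(\ga(\tg,y))$ has a constant value
$c_{i_1\dots i_j}$ on this set, and this value does not depend on the
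radii. The value of our function at $g'$ is therefore
$$\sum_jp_j\sum_{i_1,\dots,i_j}c_{i_1\dots i_j}\,v_{i_1}\cdots v_{i_j}.$$
This is a convergent power series in the $v_i$, and the coefficient of
$v_1\cdots v_k$ is $k!\,p_k\Theta_k(\ga(\tg,z))$. By Proposition
\ref{complete}, this determines $p_k\Theta_k$ for every finite $k$.
Finally $p_\infty=1-\sum p_k$. \epf

\begin{rem}\label{wild}
The characters $\mu(\Fix g)$ and $\mu(\Fixo g)$ have the same data, namely
$p_1=1$ and $\Theta_1=1$. They are different characters. To see this,
apply Lemma \ref{perturb} with $g=1$ and with $C$ nowhere dense of positive
measure. Thus the remainder in (\ref{formula}) cannot be omitted, and the
bound on it is attained.
\end{rem}

\section{The configuration attached to a character}\label{s:conf}

Throughout this section $\chi=\tau\circ\pi$ is an arbitrary character of
$G$, and $\calm$ is the von Neumann algebra generated by $\pi(G)$. We write
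$E_{\cala}$ for the trace preserving conditional expectation onto a
subalgebra $\cala$.

\subsection{Projections}

For an open set $U$, let $P_U$ be the projection onto the vectors fixed by
$\pi(N_U)$. The use of such projections follows \cite{D} and \cite{DM1}.
The projection $P_U$ lies in $\pi(N_U)''$, and
\begin{equation}\label{proj}
\pi(g)P_U\pi(g)^*=P_{gU},\qquad P_{\bigcup U_j}=\bigwedge P_{U_j}.
\end{equation}
If $U$ and $V$ are disjoint, then $P_U$ and $P_V$ commute. For a point $x$,
let $P_x$ be the supremum of the $P_U$ over all neighbourhoods $U$ of $x$.

\begin{lemma}\label{central}
There is a central projection $R\in\calm$ such that $P_U\le R\le P_x$ for
every nonempty open set $U$ and every point $x$.
\end{lemma}

\pf The projections $P_x$ commute with one another. The group $G$ is
transitive on ordered $m$-tuples of distinct points, so
$\tau(P_{x_1}\cdots P_{x_m})$ depends only on $m$. Hence
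$R_A=\bigwedge_{x\in A}P_x$ has the same trace for all countably infinite
sets $A$. Since $R_{A\cup B}\le R_A$ and $\tau$ is faithful, we get
$R_A=R_{A\cup B}=R_B$.

Call this common projection $R$. It is invariant under conjugation by
$\pi(G)$, so it is central. Taking $A\subset U$ gives $P_U\le R$, and
taking $A\ni x$ gives $R\le P_x$. \epf

\subsection{The regular part}

We need a special case of Popa's intertwining theorem \cite[Theorem 2.1
and Corollary 2.3]{Pop}.

\begin{enumerate}
\item[(P)] Let $\cala$ be a von Neumann algebra with a faithful normal
finite trace, with centre $Z$ and with no type I summand. Suppose $\cala$
is generated by a group of unitaries. Then for any
$a_1,\dots,a_m\in\cala$ and $\eps>0$, the group contains an element $u$
with $\|E_Z(a_ju)\|_2<\eps$ for all $j$.
\end{enumerate}
Indeed, the other alternative in Popa's theorem would give a nonzero normal
homomorphism from a corner of $\cala$ into the abelian algebra $Z$.

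\begin{prop}\label{regular}
We have $\tau((1-R)\pi(g))=0$ for all $g\ne1$.
\end{prop}

\pf After cutting down by $1-R$ and rescaling the trace, we may assume
that $P_U=0$ for all nonempty $U$. Choose a ball $B$ disjoint from
$g^{-1}B$, and put $\cala=\pi(N_B)''$.

The group $N_B$ has no nontrivial representation in any $U(d)$. By (B1)
such a representation would be faithful. But $N_B$ contains arbitrarily
many mutually commuting nonabelian subgroups $N_{B_1},N_{B_2},\dots$. The
commutants of $N_{B_1}\cdots N_{B_j}$ would then form an arbitrarily long
strictly decreasing chain of algebras of $d\times d$ matrices.

If $\cala$ had a type I summand, it would have a summand of the form
$M_d(C(\Omega))$. Evaluating at the points of $\Omega$, we see that $N_B$
would act trivially on this summand. This contradicts $P_B=0$. So (P)
applies, and given $m$ and $\eps$ we can choose $h_1,\dots,h_m\in N_B$
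inductively with
$$\|E_Z(\pi(h_i^{-1}h_j))\|_2<\eps\qquad(i\ne j).$$

We now use an orthogonality argument of the kind found in \cite{Be}. Put
$v_j=\pi(h_jgh_j^{-1})$. For $i\neq j$ and $l=h_i^{-1}h_j$ we have
$$\tau(v_i^*v_j)=\tau\bigl(b\,\pi(l)^*\bigr),\qquad b=\pi(g^{-1}lg).$$
The unitary $b$ commutes with $\cala$, because $g^{-1}lg$ is supported in
$g^{-1}B$. Hence $E_\cala(b)\in Z$, and
$|\tau(v_i^*v_j)|\le\|E_Z(\pi(l))\|_2<\eps$. Since $\tau(v_j)=\tau(\pi(g))$
for all $j$, we conclude that
$$|\tau(\pi(g))|^2\le\Bigl\|\frac1m\sum v_j\Bigr\|_2^2\le\frac1m+\eps .$$
Now let $m\to\infty$ and $\eps\to0$. \epf

Put $p_\infty=\tau(1-R)$. For the rest of this section we work in the
algebra $R\calm$, whose trace has total mass $1-p_\infty$. We write
$P_\emptyset=R$ and $Q_U=R-P_U$. By Lemma \ref{central}, $\tau(Q_U)\to0$
as $U$ shrinks to a point. By (\ref{proj}), $\tau(Q_U)$ is monotone and
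subadditive in $U$.

\subsection{Sets of small volume}

An open set of small volume need not be displaceable, so it cannot in
general be moved into a small ball. We cover it instead by a bounded number
of families of small cubes and move each family separately. This device
is used for a different purpose in \cite{RS}.

\begin{lemma}\label{small}
For every $\delta>0$ there is $\eta>0$ such that $\tau(Q_U)<\delta$ for
every open set $U$ with $\mu(U)<\eta$.
\end{lemma}

\pf Fix a closed cube $I$ in a Darboux chart, and choose
$g_1,\dots,g_J\in G$ such that the sets $g_jI$ cover $M$. Choose an open
cube $D\subset I$ with $J6^{2n}\tau(Q_D)<\delta$, and put
$\eta=\mu(D)/(2\cdot3^{2n})$. Suppose $\mu(U)<\eta$. By (\ref{proj}) and
normality of $\tau$, it suffices to show that
$\tau(Q_V)\le J6^{2n}\tau(Q_D)$ for every open $V$ with $\bar V\subset U$.

Fix $j$, and consider the open cubes of side $\eps$, centred at points of
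$\frac\eps2\ZZ^{2n}$, which meet $I\cap g_j^{-1}\bar V$. They cover this
set, and for small $\eps$ they lie in $g_j^{-1}U$. Sort them into $6^{2n}$
families according to the class of their centres modulo $3\eps\ZZ^{2n}$.
The cubes of one family are disjoint, so their total measure is less than
$\eta$. For small $\eps$, the cube $D$ therefore contains at least as many
cubes with centres in the same class as there are cubes in the family.

We claim that an element of $G$ takes the whole family into $D$. Move the
cubes one at a time to vacant positions in $D$, as follows. Translate the
cube by $\frac{3\eps}{2}(1,\dots,1)$. Then translate it parallel to the
axes along the lines of the shifted lattice. Finally translate it by
$-\frac{3\eps}{2}(1,\dots,1)$ into its new position. Since $2n\ge2$, its
centre always stays at distance at least $3\eps/2$, in the maximum norm,
from the centres of the other cubes. So the motion is generated by a linear
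Hamiltonian, cut off near the moving cube, which leaves the other cubes
fixed. This proves the claim.

It follows that the union $W$ of a family satisfies
$\tau(Q_{g_jW})\le\tau(Q_D)$. These $J6^{2n}$ sets $g_jW$ cover $V$, and
the lemma follows by subadditivity. \epf

\subsection{Identification of the abelian algebra}

We use Katok's Basic Lemma \cite[\S3]{K} in the following form.

\begin{enumerate}
\item[(K)] If $A,B\subset M$ are measurable, $\mu(A)=\mu(B)$ and $\eps>0$,
then there is $g\in G$ with $\mu(gA\,\triangle\,B)<\eps$.
\end{enumerate}

Let $X_k$ be the space of $k$-element subsets of $M$, with the probability
measure $\mu_k$ induced by $\mu^k$. Let $X=\bigsqcup_{k\ge0}X_k$.

\begin{prop}\label{points}
The projections $P_U$ generate an abelian subalgebra $\cald$ of $R\calm$.
There are numbers $p_k\ge0$ with sum $1-p_\infty$, and a trace preserving
$G$-equivariant isomorphism
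$$\cald\cong L^\infty(X,\nu),\qquad\nu=\sum p_k\mu_k,$$
which takes $P_U$ to the indicator function of $\{z:z\cap U=\emptyset\}$.
\end{prop}

\pf Let $U$ and $V$ be open, with $\mu(U\triangle V)<\eta$. Choose an open
set $W\supset U\triangle V$ with $\mu(W)<\eta$. Then
$Q_U\le Q_{U\cup V}\le Q_U\vee Q_W$, and the same holds with $V$ in place
of $U$. By Lemma \ref{small}, $\|P_U-P_V\|_1<2\delta$. Thus $U\mapsto P_U$
extends to a uniformly continuous, equivariant, projection valued map
$A\mapsto P_A$ on the measure algebra of $M$.

Any two measurable sets can be approximated by sets $W_1\cup W_2$ and
$W_1\cup W_3$, where $W_1,W_2,W_3$ are open and pairwise disjoint. The
projections $P_{W_i}$ commute. Passing to the limit, we find that all the
$P_A$ commute and that $P_{A\cup B}=P_AP_B$. By (K), we have
$\tau(P_A)=F(\mu(A))$ for a continuous function $F$ on $[0,1]$, with
$F(0)=1-p_\infty$.

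Choose nested partitions of $M$ into $m=2,4,8,\dots$ cells of equal
measure. Let $K_m$ be the sum of the projections $R-P_A$ over the cells $A$
of the partition into $m$ cells. Regard $K_m$ as an integer valued
function on a measure space representing $\cald$. The $K_m$ increase to a
limit $K\le\infty$. Let $t\in(0,1)$ be a dyadic rational. For large $m$,
averaging $P_A$ over all unions $A$ of $tm$ cells gives
$$F(t)=\tau\Bigl(\binom{m-K_m}{tm}\Big/\binom{m}{tm}\Bigr).$$
The ratio is at most $(1-t)^{K_m}$, and it tends to $(1-t)^K$ where $K$ is
finite. Let $p_k$ be the measure of the set $\{K=k\}$. Dominated
convergence gives $F(t)=\sum_{k<\infty}p_k(1-t)^k$. By continuity this
holds on all of $[0,1]$, and $t=0$ gives $\sum p_k=1-p_\infty$.

The indicator functions $I_A$ of the sets $\{z:z\cap A=\emptyset\}$
generate $L^\infty(X,\nu)$. They satisfy $I_{A\cup B}=I_AI_B$ and
$\int I_A\,d\nu=F(\mu(A))$. Hence $P_A\mapsto I_A$ extends to a trace
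preserving isomorphism, which is equivariant by (\ref{proj}). \epf

\section{The fixed point formula}\label{s:formula}

We keep the notation of \S\ref{s:conf}, and define
$$\theta_g=E_\cald(R\,\pi(g))\in L^\infty(X,\nu).$$
Then $|\theta_g|\le1$ and $\theta_{hgh^{-1}}=\theta_g\circ h^{-1}$. By
Proposition \ref{regular},
\begin{equation}\label{integral}
\chi(g)=p_\infty\delta_1(g)+\int_X\theta_g\,d\nu .
\end{equation}

\subsection{Localization at the fixed points}

\begin{lemma}\label{support}
The function $\theta_g$ vanishes at almost every $z$ not contained in
$\Fix g$.
\end{lemma}

\pf For $a\in\cald$ we have $\pi(g)a=(a\circ g^{-1})\pi(g)$. Applying
$E_\cald$ gives $(a-a\circ g^{-1})\theta_g=0$. Letting $a$ run through a
countable family that separates points, we see that $\theta_g=0$ almost
everywhere on $\{gz\ne z\}$. If $gz=z$ but $z\not\subset\Fix g$, then
$z_j=gz_i$ for some $i\ne j$. Such configurations form a null set. \epf

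\begin{prop}\label{interior}
If $p_k>0$, there is $\Theta_k\in\calt_k$ such that for every $g$,
$$\theta_g(z)=\Theta_k(\ga(\tg,z))$$
for almost every $z\in X_k$ contained in $\Fixo g$.
\end{prop}

\pf Let $z\in X_k$ and $g\in G^z$. Choose disjoint balls $V_i\ni z_i$ in
$\Fixo g$, and regard $V=V_1\times\dots\times V_k$ as a subset of $X_k$.
Every Hamiltonian diffeomorphism supported in one of the $V_i$ commutes
with $g$, and so it preserves $\theta_g$. These diffeomorphisms include all
small translations of compact subsets of $V_i$. Hence $\theta_g$ is almost
everywhere constant on $V$.

Call this constant $\vartheta_z(g)$. If $e_V\in\cald$ is the indicator
function of $V$, then
$$\vartheta_z(g)=\tau(e_V\pi(g))/\tau(e_V).$$
The same $V$ can be used for any finite subset of $G^z$, and $e_V$ commutes
with the corresponding unitaries. So $\vartheta_z$ is positive definite on
$G^z$. Also
\begin{equation}\label{equiv}
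\vartheta_{hz}(hgh^{-1})=\vartheta_z(g)\qquad(h\in G),
\end{equation}
and in particular $\vartheta_z$ is a character of $G^z$.

Suppose $g\in N_{M\setminus z}$. For small $V_i$ we then have $g\in N_U$,
where $U=M\setminus\bigcup\bar V_i$. By Proposition \ref{points},
$e_V\le P_U$. Thus $\pi(g)e_V=e_V$, and $\vartheta_z(g)=1$.

By Proposition \ref{complete}, the pullback of $\vartheta_z$ to $\tG^z$
therefore descends to a character $\Theta_k$ of $\Ga_k$. It equals $1$ on
$w_k(\pi_1G)$, because $\pi_1G$ maps to the identity of $G$. It does not
depend on the ordered tuple $z$, by (\ref{equiv}), Lemma \ref{gamma}(2)
and the transitivity of $G$ on ordered tuples. Since $\vartheta_z$ does not
depend on the ordering of $z$, the character $\Theta_k$ is
$S_k$-invariant. \epf

\subsection{Proof of Theorem \ref{main}}

Formula (\ref{formula}) follows from (\ref{integral}), Lemma \ref{support}
and Proposition \ref{interior}. The remainder $r(g)$ is the integral of
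$\theta_g$ over the configurations contained in $\Fix g$ but not in
$\Fixo g$, so the bound on it follows from $|\theta_g|\le1$. Uniqueness is
Proposition \ref{unique}. This proves (1), and (2) follows from
Proposition \ref{exist}.

For (3), suppose that $\calm$ is a factor. If $R=0$, then $\chi=\delta_1$.
Otherwise $R=1$. The indicator function of each $X_k$ is $G$-invariant and
hence central, so $p_k=1$ for one value of $k$. Suppose that
$$\Theta_k=t\Theta'+(1-t)\Theta'',\qquad
\Theta',\Theta''\in\calt_k,\quad0<t<1 .$$
We must show that $\Theta'=\Theta_k$.

Let $\caln$ be the linear span of the elements $\pi(g)a$, where $a\in\cald$
vanishes outside $\{z:z\subset\Fixo g\}$. These elements commute with
$\cald$, and $\pi(g)a\cdot\pi(h)b=\pi(gh)ab$. So $\caln$ is a unital
$*$-algebra, invariant under conjugation by $\pi(G)$. On formal sums of
such elements define a linear functional by
$$\tau'(\pi(g)a)=\int a(z)\,\Theta'(\ga(\tg,z))\,d\nu(z).$$
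By Proposition \ref{interior}, $\tau$ is given by the same formula with
$\Theta_k$ in place of $\Theta'$. Both $\Theta'$ and $\Theta_k-t\Theta'$
are positive definite. Applying this at each $z$ gives
$$0\le t\,\tau'(x^*x)\le\tau(x^*x).$$
The Cauchy--Schwarz inequality now gives $|\tau'(x)|\le t^{-1/2}\|x\|_2$.

Thus $\tau'$ is well defined on $\caln$, and it is represented by a unique
vector in the closure of $\caln$ in $L^2(\calm)$. By Lemma
\ref{gamma}(2), $\tau'$ is invariant under conjugation by $\pi(G)$, and
hence so is this vector. Since $\calm$ is a factor, the vector is a scalar.
As $\tau'(1)=1$, we get $\tau'=\tau$ on $\caln$. The integrands are locally
constant and $\ga(\cdot,z)$ is onto, so $\Theta'=\Theta_k$.

Conversely, let $\Theta$ be an extreme point of $\calt_k$, and consider the
set of characters whose data are $p_k=1$ and $\Theta_k=\Theta$. By
Proposition \ref{unique}, it is the set of characters that agree with
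$\chi_\Theta$ on tame elements. So it is nonempty, compact and convex. By
uniqueness of the data, the functions $p_j\Theta_j$ depend affinely on
$\chi$, so this set is a face of the set of all characters. By the
Krein--Milman theorem it contains an extremal character. \epf

\begin{cor}
Every character of $G$ takes a single value, namely $p_0$, on all elements
whose fixed set has measure zero. The only character that is continuous in
the $C^\infty$ topology, or in the Hofer metric, is the trivial one.
\end{cor}

\pf The first statement is a special case of (\ref{formula}). By Lemma
\ref{perturb} with $C=\emptyset$ and $g=1$, such elements accumulate at the
identity in both topologies. So continuity forces $p_0=1$. \epf

\section{Continuous characters}\label{s:cont}

\subsection{Approximation by almost tame elements}

\begin{lemma}\label{approx}
For every $g\in G$ there is a small sequence $h_j$ such that the elements
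$g_j=h_j^{-1}g$ satisfy $\mu(\Fix g_j\setminus\Fixo g_j)\to0$.
\end{lemma}

\pf Let $C$ be the closed set of fixed points at which $g$ is tangent to
the identity to infinite order. It has full measure in $\Fix g$. Choose
finitely many disjoint open sets, each relatively compact in a Darboux
chart, which cover $M$ up to a null set. In each chart take the standard
grid of cubes of side $\eps$, and keep those closed cubes $I$ that lie in
the chosen open set and meet $C$. As $\eps\to0$, the union of these cubes
differs from $C$ by a set of measure $o(1)$.

Fix $\delta>0$, and let $I'$ be the cube concentric with $I$ of side
$(1-2\delta)\eps$. By Taylor's theorem, $g$ differs from the identity on a
neighbourhood of $I$ by $O(\eps^N)$ in $C^r$, for all $N$ and $r$,
uniformly in $I$. So $g$ has a generating function there, and after
subtracting a constant this function satisfies the same estimates.

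Multiply the generating function by a cutoff function which is supported
well inside $I$ and equals $1$ on the concentric cube of side
$(1-\delta)\eps$. For small $\eps$ we obtain a symplectomorphism $h_I$,
supported in $I$ and equal to $g$ on $I'$. Scaling the generating function
by $t\in[0,1]$ shows that $h_I$ is the time-one map of a Hamiltonian which
is supported in $I$ and is $O(\eps^N)$ in $C^r$ for all $N$ and $r$.

Put $h=\prod h_I$. The points moved by $h$ lie in the sets $I\setminus I'$
and $I'\setminus\Fix g$, whose total measure is $O(\delta)+o(1)$. The map
$h^{-1}g$ is the identity on each $I'$. Its other fixed points lie in the
sets $I\setminus I'$ or in $\Fix g\setminus\bigcup I$, and these again have
total measure $O(\delta)+o(1)$. Now let $\delta\to0$, choosing $\eps$
sufficiently small for each $\delta$. \epf

\subsection{Proof of Theorem \ref{cont}}

We proceed in three steps.

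\medskip
\noindent{\it Step 1: the functions {\rm(\ref{contformula})} are continuous
characters.} Consider tuples of distinct fixed points at which $dg$ is the
identity. Two nearby tuples trace $C^1$-close loops and have close vectors
$a$. So their invariants agree up to conjugacy and multiplication by a
small element of $\RR^k$. By (\ref{krein}) and the continuity of
$\Theta_k$, the integrand is continuous on the set of these tuples.

The proof of Proposition \ref{exist}, with $G^z$ replaced by the stabilizer
of the framed configuration, shows that (\ref{contformula}) is a character.
It satisfies (\ref{formula}) with the given data.

Let $g_j$ be a small sequence, lifted to $\tG$ by means of its small
Hamiltonians. Fix a compact set of tuples of distinct points. For those $z$
in it at which $\ga(\tg_j,z)$ is defined, the loop is uniformly $C^1$-close
to a constant loop. So for large $j$ the class $\ga(\tg_j,z)$ is
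represented by an element of $\RR^k$, which tends uniformly to $0$. Since
also $\mu(\Fix g_j)\to1$, each integral in (\ref{contformula}) tends to
$1$.

\medskip
\noindent{\it Step 2: a continuous character has $p_\infty=0$ and
continuous $\Theta_k$.} By (\ref{integral}), for $g\ne1$ we have
\begin{equation}\label{defect}
1-\Rea\chi(g)=p_\infty+\int_X(1-\Rea\theta_g)\,d\nu,
\end{equation}
and the integrand is nonnegative.

Let $k\ge1$, and let $b^j$ be a sequence of nonzero vectors tending to $0$
in $\RR^k$. Fix balls $V_1,\dots,V_k$ with disjoint closures and total
measure less than $\frac12$. Choose functions $\beta_i^j$ with values in
$[0,1]$, equal to $1$ on $V_i$ and supported in disjoint neighbourhoods
that shrink to the $\bar V_i$ as $j\to\infty$. For large $j$ there is a
unique normalized Hamiltonian
$$H^j=\sum_ia^j_i\beta^j_i+\text{constant}$$
that equals $b_i^j$ on $V_i$, and $|a^j|=O(|b^j|)$. If the neighbourhoods
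shrink slowly enough, then $H^j\to0$ in $C^\infty$. The time-one maps $g_j$
then form a small sequence, and $g_j\ne1$ for large $j$.

On $V_1\times\dots\times V_k$ we have $\ga(\tg_j,z)=b^j$. So
(\ref{defect}) gives $p_\infty=0$, and it gives $\Theta_k(b^j)\to1$ if
$p_k>0$. By (\ref{krein}), $\Theta_k$ is continuous.

\medskip
\noindent{\it Step 3: a continuous character is determined by its data.}
Let $\chi$ be continuous, and let $\chi'$ be the character
(\ref{contformula}) with the same data. Given $g$, take $g_j$ as in Lemma
\ref{approx}. By (\ref{krein}), $\chi(g_j)\to\chi(g)$ and
$\chi'(g_j)\to\chi'(g)$. On the other hand, Theorem \ref{main} gives
$$|\chi(g_j)-\chi'(g_j)|\le
2\sum_kp_k\bigl(\mu(\Fix g_j)^k-\mu(\Fixo g_j)^k\bigr)\longrightarrow0 .$$
Hence $\chi=\chi'$.

\medskip
It remains to treat extremality. One implication is Theorem \ref{main}(3).
For the other, note that the continuous characters form a face, because
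every character has real part at most $1$. Suppose that $p_k=1$, that
$\Theta_k$ is extreme, and that $\chi$ is a proper convex combination of
two characters. Both of these are continuous and have the same data as
$\chi$. By Step 3 they are equal to $\chi$. \epf

\subsection{Manifolds of dimension at least four}

Write $\Ga=\Ga_1$ and $w=w_1$.

\begin{prop}\label{product}
If $\dim M\ge4$, then $\Ga_k=\Ga^k$. The extreme points of $\calt_k$ are
the symmetrizations of the products $\rho_1\otimes\dots\otimes\rho_k$,
where the $\rho_i$ are extremal characters of $\Ga$ such that
$\prod_i\rho_i(w(\lambda))=1$ for all $\lambda\in\pi_1G$. The $\rho_i$ are
unique up to order. For such a symmetrization $\Theta$,
$$\chi_\Theta(g)=\prod_{i=1}^k\int_{\Fixo g}\rho_i(\ga(\tg,x))\,d\mu(x).$$
\end{prop}

\pf The space $F_k$ is the complement in $(F_1)^k$ of submanifolds of
codimension $2n\ge4$. Loops and homotopies can be perturbed off these
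submanifolds. Perturbing a homotopy while fixing its boundary does not
change the areas in (\ref{area}). Hence $\Ga_k=\Ga^k$, with $S_k$ permuting
the factors and with $w_k=(w,\dots,w)$.

The extremal characters of $\Ga^k$ are the products of extremal characters
of $\Ga$ \cite{Th1}. The set $\calt_k$ is a face of the set of all
$S_k$-invariant characters. If $\Theta$ is extreme in $\calt_k$, the
characters whose symmetrization is $\Theta$ therefore form a nonempty
closed face of the set of characters of $\Ga^k$. This face contains an
extremal character, which must equal $1$ on $w_k(\pi_1G)$.

Conversely, an average of finitely many extremal characters generates a
finite direct sum of factors, with one summand for each distinct
character. So every character dominated by a multiple of this average is a
combination of those extremal characters, and the coefficients are unique.
This shows that the symmetrization of an extremal character is extreme
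among $S_k$-invariant characters, and that it determines the $\rho_i$ up to
order. The last formula is Fubini's theorem. \epf

\noindent{\bf Proof of Corollary \ref{explicit}:} If $M$ is simply
connected, capping off loops by discs identifies $\Ga$ with the abelian
group
$$(\RR\oplus\ZZ)\big/\{(\om(A),c_1(A)):A\in\pi_2M\}.$$
Under this identification $\ga(\tg,x)=(S(x),m(x))$. The extremal characters
of an abelian group are its homomorphisms to the circle. The symmetrization
of $\rho_1\otimes\dots\otimes\rho_k$ is continuous exactly when each
$\rho_i$ is continuous on $\RR$, that is, when
$$\rho_i(S,m)=e^{2\pi\sqrt{-1}\,(t_iS+s_im)}.$$
Condition (1) says that $\rho_i$ is well defined on $\Ga$. Condition (2) is
the condition on $w$ in Proposition \ref{product}. The corollary now
follows from that proposition and Theorem \ref{cont}. \epf

\begin{rem}
If $M$ is a surface, then $\Ga_k$ is a central extension of the framed pure
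braid group of $M$ on $k$ strands. Theorems \ref{main} and \ref{cont} then
describe the characters of $\Ham(M,\om)$ in terms of characters of these
groups. By Theorem \ref{main}(2) and Proposition \ref{unique}, distinct
elements of $\calt_k$ give distinct characters of $G$, so this dependence
cannot be removed.
\end{rem}

\end{document}
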